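\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\usepackage[T1]{fontenc}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\pg}{\widetilde{p}_{g}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\length}{length}
\numberwithin{equation}{section}

\begin{document}
\title{A short proof of the inequality between the spectral genus and the Milnor number}
\author{Claude}
\date{Autonomous unpublished manuscript}

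\begin{abstract}
Eriksson and Freixas i Montplet conjectured that the spectral genus and the Milnor number of an $n$-dimensional isolated hypersurface singularity satisfy
$$\pg\leq\frac{\mu-1}{(n+2)!},$$
and proved it for four classes of singularities. We give a short proof of their theorem, in which one computation covers all plane curves. We then prove the inequality for every isolated hypersurface singularity, by differentiating a truncated exponential in positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{} In 2024, Eriksson and Freixas i Montplet \cite{EF} attached a new invariant to a germ $f\colon(\CC^{n+1},0)\to(\CC,0)$ with an isolated critical point, where $n\geq1$. If $\mu$ is the Milnor number and $\alpha_1,\ldots,\alpha_\mu\in(0,n+1)$ are the spectral numbers, their \emph{spectral genus} is
\[
 \pg=\sum_{\alpha_j<1}(1-\alpha_j),
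\]
cf.\ \cite[\S2.3]{EF}. Guided by Durfee's conjecture and by the asymptotics of analytic torsion, they predicted that
\begin{equation}\label{eq:strong}
 (n+2)!\,\pg\leq\mu-1.
\end{equation}
This is the \emph{strong form} of their conjecture. The \emph{weak form} asks for $(n+2)!\,\pg<\mu$.

\subsection{} Our first purpose is to reprove the main theorem of \cite{EF}.

\begin{theoremA}[Eriksson--Freixas i Montplet]
The inequality \eqref{eq:strong} holds for:
\begin{enumerate}[label=(\roman*)]
 \item homogeneous singularities of any dimension;
 \item quasi-homogeneous plane curve singularities;
 \item irreducible plane curve singularities;
 \item $f(x_0^k,\ldots,x_n^k)$, where $f$ is convenient and Newton non-degenerate and $k$ is large.
\end{enumerate}
\end{theoremA}

Most of the original proof is devoted to curves. Case (ii) goes through three normal forms and a lattice sum of Mordell. Case (iii) goes through the description of the spectrum by Puiseux pairs, followed by several telescoping estimates. We replace all of this by computing the mean and the variance of one divisor on an embedded resolution, which works for every plane curve. In case (iv), Jensen's inequality replaces the Euler--Maclaurin formula of Berline--Vergne. The proof occupies Sections \ref{sec:curves} and \ref{sec:Newton}.

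\subsection{} A second short argument, in Section \ref{sec:general}, removes the hypotheses altogether.

\begin{theoremB}
The inequality \eqref{eq:strong} holds for every isolated hypersurface singularity of dimension $n\geq1$. Equality occurs exactly for ordinary double points and for the plane cusp $x^2+y^3$.
\end{theoremB}

This also contains the second theorem of \cite{EF}, the weak form for curves and for quasi-homogeneous singularities. That was deduced there from theorems of N\'emethi and Yau--Zhang on Durfee's conjecture, which we do not need. The idea is to reduce modulo $p$ and consider the ideal generated by the derivatives of $f^a$ of order less than $p$. Its colength is bounded below in terms of the spectrum, and the sum of these colengths over $a<p$ is bounded above in terms of $\mu$.

\subsection{} The closest earlier results are the following. Liu, Yau and Zhang \cite[Corollary 3]{LYZ} recently obtained the weak form for $n\geq2$ from their proof of the generalized Yau geometric conjecture. They already use differential operators of order less than $p$ and the Cartier isomorphism, applied to logarithmic complexes on a resolution. They also describe a proof of the Durfee inequality proposed by Du, which compares a polar intersection with a count of Frobenius coefficients. We know that work only through \cite[\S1.2]{LYZ}. Eriksson and Freixas i Montplet \cite{EF2} reproved the weak form for quasi-homogeneous singularities by convexity. Our computation for curves is a variant of Tan's computation of the Chern numbers of a singular fiber \cite[\S1.1, Theorem 3.1]{Tan}, without the semi-stable reduction. We are not aware of an earlier proof of \eqref{eq:strong} in general. The proofs of Theorems A and B use no result from these papers or from \cite{EF}.

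\section{Invariants of isolated singularities}

In this section, we fix notation and recall how the small spectral numbers are read off from a resolution. The multiplicity of $f$ is denoted by $d\geq2$, the maximal ideal at the origin by $\mm$, and the colength of an ideal $I$ by $\col I$.

\subsection{} Put $\ell(t)=\#\{j\mid\alpha_j\leq t\}$. Then
\begin{equation}\label{eq:integral}
 \int_0^t\ell(s)\,ds=\sum_{\alpha_j<t}(t-\alpha_j),\qquad\text{and in particular}\qquad\pg=\int_0^1\ell(t)\,dt.
\end{equation}

\subsection{}\label{subsec:resolution} By finite determinacy we may suppose that $f$ is a polynomial. Let $U$ be an affine neighborhood of $0$ containing no other critical point. Let $\pi\colon Y\to U$ be a log resolution of $f$ which is an isomorphism over $U\setminus\{0\}$, and put $F=\dv(\pi^*f)$ and $dx=dx_0\wedge\cdots\wedge dx_n$. An effective divisor $Z$ supported on $\pi^{-1}(0)$ defines an ideal of finite colength
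\[
 I(Z)=\{g\in\mathcal O_{U,0}\mid\dv(\pi^*(g\,dx))\geq Z\}.
\]
For $0\leq t<1$, the round-down $\lfloor tF\rfloor$ is such a divisor, and $I(\lfloor tF\rfloor)$ is the multiplier ideal of $f^t$. By Varchenko \cite{Var}, in the formulation of Budur \cite{Budur}, the multiplicity of $\alpha\in(0,1)$ in the spectrum is the jump at $t=\alpha$ of the colength of this ideal. That is,
\begin{equation}\label{eq:dictionary}
 \ell(t)=\col I(\lfloor tF\rfloor)\qquad\text{for}\quad0\leq t<1.
\end{equation}

\subsection{}\label{subsec:TS} Adding the square of a new variable to $f$ preserves $\mu$ and adds $1/2$ to each spectral number \cite[Theorem 7.3]{Var}. A germ with $\mu\leq2$ is equivalent to $x_0^{\mu+1}+x_1^2+\cdots+x_n^2$, and its spectral numbers are $n/2+j/(\mu+1)$ for $1\leq j\leq\mu$. Hence $\pg=0$ for these germs, except for the plane cusp, where $\pg=1/6$. Theorem B is therefore true when $\mu\leq2$.

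\section{Plane curve singularities}\label{sec:curves}

In this section, we prove the following statement. Together with \S\ref{subsec:TS}, it gives cases (ii) and (iii) of Theorem A, and Theorem B for $n=1$.

\begin{theorem}\label{thm:curves}
If $n=1$ and $\mu\geq3$, then $6\pg<\mu-1$.
\end{theorem}

\subsection{} We construct $\pi$ by blowing up the origin, and then successive points of the strict transform of the curve. For each center $P$, let $m_P\geq1$ be the multiplicity of the strict transform at $P$, and let $e_P\in\{0,1,2\}$ be the number of exceptional curves through $P$. Only the origin has $e_P=0$, and there $m_P=d$.

Let $E_P$ be the total transform on $Y$ of the curve created by blowing up $P$. The $E_P$ form a basis of the exceptional divisors, with $E_P\cdot E_Q=-\delta_{PQ}$. Near $\pi^{-1}(0)$, write
\[
 F=\sum_iN_iD_i=C+H,
\]
where the $D_i$ are the components, $C$ is the strict transform and $H$ is exceptional. Let $E$ be the reduced exceptional divisor. Following the blow-ups one at a time gives
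\[
 H=\sum_Pm_PE_P,\qquad E=\sum_P(1-e_P)E_P,\qquad-\sum_{D_i\subset E}D_i^2=\sum_P(1+e_P).
\]
Since $F\cdot D_i=0$ for $D_i\subset E$, we have $C\cdot H=\sum m_P^2$, and the number of branches is $r=C\cdot E=\sum m_P(1-e_P)$. Milnor's formula $\mu=2\delta-r+1$ \cite[Theorem 10.5]{Milnor}, where $2\delta=\sum m_P(m_P-1)$, becomes
\begin{equation}\label{eq:mu}
 \mu-1=\sum_Pm_P(m_P+e_P-2).
\end{equation}

\begin{lemma}\label{lemma:conditions}
If $Z=\sum z_PE_P$ is effective, then $\col I(Z)\leq\frac12\sum z_P(z_P-1)$.
\end{lemma}
\begin{proof}
We impose the conditions in the order of the blow-ups. Suppose that $g\,dx$ satisfies those preceding $P$. Near $P$ it is then of the form $\zeta g'\,du\wedge dv$, where $\zeta$ is an equation of the image of $Z$ and $g'$ is regular. The form $du\wedge dv$ acquires a simple zero on the new curve. So the next condition says that $g'$ has multiplicity at least $z_P-1$ at $P$, and this amounts to at most $z_P(z_P-1)/2$ linear conditions on $g$.
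\end{proof}

\subsection{} We now average the lemma over the divisors $\lfloor tF\rfloor$.

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $\sigma(t)=t-\lfloor t\rfloor-\frac12$. Its Fourier series is $-\sum_{k\geq1}\sin(2\pi kt)/(\pi k)$. Hence, for positive integers $N$ and $N'$,
\begin{equation}\label{eq:sawtooth}
 \int_0^1\sigma(Nt)\,dt=0,\qquad\int_0^1\sigma(Nt)^2\,dt=\frac1{12},\qquad\int_0^1\sigma(Nt)\sigma(N't)\,dt>0.
\end{equation}
For $0\leq t<1$ we have $\lfloor Nt\rfloor=\frac12(N-1)+N\sigma(t)-\sigma(Nt)$, so that
\[
 \lfloor tF\rfloor=\tfrac12(H-E)+X_t,\qquad X_t=\sum_iN_iy_iD_i,\qquad y_i=\sigma(t)-\frac{\sigma(N_it)}{N_i}.
\]
Here $y_i=0$ on the components of $C$. Thus $X_t$ is exceptional, and it has mean zero. The coordinates of $H-E$ in the basis $(E_P)$ are $m_P+e_P-1$, and $-X_t^2$ is the sum of the squares of the coordinates of $X_t$. By \eqref{eq:integral}, \eqref{eq:dictionary} and Lemma \ref{lemma:conditions},
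\begin{equation}\label{eq:mean}
 24\pg\leq3\sum_P(m_P+e_P-1)(m_P+e_P-3)+12\int_0^1(-X_t^2)\,dt.
\end{equation}

For $D_i\subset E$, the relation $F\cdot D_i=0$ says that $-N_iD_i^2$ is the sum of the $N_j$ over the neighbors $D_j$ of $D_i$. Summing over the edges $\{i,j\}$ of the dual graph of $F$, we deduce
\[
 -X_t^2=\sum_{\{i,j\}}N_iN_j(y_i-y_j)^2
 =\sum_{\{i,j\}}N_iN_j\left(\frac{\sigma(N_it)}{N_i}-\frac{\sigma(N_jt)}{N_j}\right)^2.
\]
By \eqref{eq:sawtooth} and the same relation,
\begin{equation}\label{eq:variance}
 12\int_0^1(-X_t^2)\,dt<\sum_{\{i,j\}}\left(\frac{N_j}{N_i}+\frac{N_i}{N_j}\right)
 =C\cdot H-\sum_{D_i\subset E}D_i^2=\sum_P(m_P^2+1+e_P).
\end{equation}
We combine \eqref{eq:mu}, \eqref{eq:mean} and \eqref{eq:variance} by means of the identity
\[
 4m(m+e-2)-3(m+e-1)(m+e-3)-(m^2+1+e)=(2-e)(2m+3e-5).
\]
The result is
\[
 4(\mu-1-6\pg)>4d-10+2\sum_{e_P=1}(m_P-1).
\]
If the right hand side were negative, then $d=2$ and the strict transform would be smooth after the first blow-up. This would give $\delta=1$ and $\mu\leq2$, which is excluded.
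\end{proof}

\section{Homogeneous singularities and large Newton polyhedra}\label{sec:Newton}

In this section, we finish the proof of Theorem A. Both remaining cases also follow from Theorem B, whose proof does not use this section.

\subsection{Homogeneous singularities} One blow-up resolves $f$, so \eqref{eq:dictionary} gives $\ell(t)=\binom{\lfloor td\rfloor}{n+1}$. Integrating, we recover the value $\pg=\frac1d\binom d{n+2}$ found in \cite{EF}. Thus $(n+2)!\,\pg=(d-1)(d-2)\cdots(d-n-1)$ is an integer smaller than $\mu=(d-1)^{n+1}$. This proves (i).

\subsection{Large Newton polyhedra} Let $f$ be convenient and non-degenerate. Let $\phi$ be the concave, piecewise linear function on $\RR_{\geq0}^{n+1}$ which is homogeneous of degree one and equals $1$ on the compact faces of the Newton polyhedron. Let $V$ be the volume of $\{\phi\leq1\}$, and let $V'>0$ be the sum of the $n$-dimensional volumes of its intersections with the coordinate hyperplanes. Put $\psi=\max(1-\phi,0)$. The germ $f(x_0^k,\ldots,x_n^k)$ is again convenient and non-degenerate, and the formulas of Kouchnirenko \cite{Kou} and M.~Saito \cite{Saito} give its invariants as
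\[
 \mu(k)=(n+1)!\,Vk^{n+1}-n!\,V'k^n+O(k^{n-1}),\qquad\pg(k)=\sum_{v\in\ZZ_{>0}^{n+1}}\psi(v/k).
\]

Since $\psi$ is convex, $\psi(v/k)$ is at most the mean of $\psi$ on the cube of side $1/k$ centered at $v/k$. These cubes tile the orthant with the slabs $0\leq x_i<1/(2k)$ removed. As $\psi$ is Lipschitz with compact support, we get
\[
 \pg(k)\leq k^{n+1}\int\psi-\frac{k^n}2\sum_i\int_{x_i=0}\psi+O(k^{n-1}).
\]
By homogeneity $\int\psi=\int_0^1\vol\{\phi\leq s\}\,ds=V/(n+2)$, and likewise $\sum_i\int_{x_i=0}\psi=V'/(n+1)$. Therefore
\[
 \frac{\mu(k)}{(n+2)!}-\pg(k)\geq\frac{nV'}{2(n+1)(n+2)}\,k^n+O(k^{n-1}),
\]
which tends to $+\infty$. This proves (iv), and completes the proof of Theorem A. \qed

\section{Arbitrary isolated singularities}\label{sec:general}

In this section, we establish two estimates by reduction modulo $p$, and deduce Theorem B.

\begin{theorem}\label{thm:estimates}
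For $n\geq1$ and $0<t\leq1$,
\begin{equation}\label{eq:first}
 \int_0^t\ell(s)\,ds\leq\frac{\mu\,t^{n+2}}{(n+2)!}.
\end{equation}
For $n\geq2$, moreover,
\begin{equation}\label{eq:second}
 \pg+\frac{1-2/d}{(n+1)!}\leq\frac{\mu}{(n+2)!}.
\end{equation}
\end{theorem}

\subsection{} The data of \S\ref{subsec:resolution} are defined over a finitely generated subring of $\CC$, and only finitely many divisors $\lfloor tF\rfloor$ occur for $0\leq t<1$. By generic flatness and generic base change, we can specialize them to algebraically closed fields $\kappa$ of arbitrarily large characteristic $p$, preserving the following properties. The variety $Y$ is smooth, $\pi$ is proper and birational, the multiplicities of $F$ are unchanged, $f\in\mm^d$, the Jacobian ideal $J=(\partial_0f,\ldots,\partial_nf)$ has colength $\mu$, and \eqref{eq:dictionary} holds. Here $\mu$ and $\ell$ remain the invariants of the complex germ.

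We work in $A=\kappa[x_0,\ldots,x_n]_{\mm}$. For $0\leq a<p$, define the ideal
\[
 \dd_a=\bigl(\partial^\nu(f^a)\ \big|\ |\nu|<p\bigr)\subseteq A,
\]
where $\partial^\nu=\partial_0^{\nu_0}\cdots\partial_n^{\nu_n}$ and $|\nu|=\sum\nu_i$. We first bound the colengths from above.

\begin{lemma}\label{lemma:upper}
For $1\leq q\leq p$, we have $\displaystyle\sum_{a<q}\col\dd_a\leq\mu\binom{q+n}{n+2}$.
\end{lemma}
\begin{proof}
In the ring $M=A[T]/(T^q)$, consider the unit
\[
 \Phi=\sum_{a<q}\frac{f^aT^a}{a!},\qquad\text{which satisfies}\quad\partial_i\Phi=T(\partial_if)\,\Phi.
\]
Let $W\subseteq M$ be the $A$-submodule generated by the $\partial^\nu\Phi$ with $|\nu|<q$. Then $W\subseteq\bigoplus_{a<q}\dd_aT^a$, and so
\[
 \sum_{a<q}\col\dd_a\leq\length(M/W)=\length(M/\Phi^{-1}W).
\]
By induction on $|\nu|$,
\[
 \Phi^{-1}\partial^\nu\Phi=T^{|\nu|}\prod_i(\partial_if)^{\nu_i}+(\text{terms of lower degree in }T).
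\]
Filtering $M$ by the degree in $T$, we conclude that $\length(M/\Phi^{-1}W)\leq\sum_{a<q}\col J^a$. Finally, $J^j/J^{j+1}$ is generated over $A/J$ by $\binom{j+n}{n}$ elements. Hence $\col J^a\leq\mu\binom{a+n}{n+1}$, and we sum over $a<q$.
\end{proof}

\subsection{} For an ideal $I\subseteq A$, let $I^{[p]}$ be the ideal generated by the $p$-th powers of its elements. It is stable under the $\partial_i$. The ring $A$ is free over its subring of $p$-th powers, with basis the monomials $x^\beta$, $0\leq\beta_i<p$. Consequently
\[
 \col I^{[p]}=p^{n+1}\col I\qquad\text{and}\qquad(I^{[p]}:g^p)=(I:g)^{[p]}.
\]
For such an exponent $\beta$, we put $\beta^*=(p-1-\beta_0,\ldots,p-1-\beta_n)$. The next lemma is the easy inclusion of test ideals in multiplier ideals, cf.\ \cite{HY,BMS}. We include its proof.

\begin{lemma}\label{lemma:Cartier}
Let $Z$ be an effective divisor supported on $\pi^{-1}(0)$. If $h\in A$ satisfies $\dv(\pi^*h)\geq pZ$, then $h\in I(Z)^{[p]}$.
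\end{lemma}
\begin{proof}
We use the Cartier operator $\mathsf C$ on rational forms of top degree \cite[\S1.3]{BK}. It is additive, satisfies $\mathsf C(\zeta^p\omega)=\zeta\,\mathsf C(\omega)$, and preserves regularity on every smooth birational model. For $0\leq\beta_i<p$, it sends $x^\beta dx$ to $dx$ if $\beta^*=0$, and to $0$ otherwise. Hence, if $h=\sum h_\beta^px^\beta$, then $h_\beta\,dx=\mathsf C(x^{\beta^*}h\,dx)$. Locally on $Y$ we have $x^{\beta^*}h\,dx=\zeta^p\omega$, with $\zeta$ an equation of $Z$ and $\omega$ regular. Thus $h_\beta\,dx=\zeta\,\mathsf C(\omega)$, and $h_\beta\in I(Z)$.
\end{proof}

We can now bound the colengths from below.

\begin{lemma}\label{lemma:lower}
Let $0\leq a<p$. Then $\col\dd_a\geq p^{n+1}\ell(a/p)$. If $n\geq2$ and $ad\geq2p$, then
\[
 \col\dd_a\geq p^{n+1}\ell(a/p)+\binom{p+n-1}{n+1}.
\]
\end{lemma}
\begin{proof}
Put $Z=\lfloor aF/p\rfloor$ and $I=I(Z)$. Lemma \ref{lemma:Cartier} gives $f^a\in I^{[p]}$. Hence $\dd_a\subseteq I^{[p]}$, which proves the first claim. For the second, it suffices to show that $I^{[p]}/\dd_a$ surjects onto $A/\mm^{p-1}$. If $I=A$, this follows from $f^a\in\mm^{2p}$.

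Suppose that $I\neq A$, and choose $h\notin I$ with $\mm h\subseteq I$. Along some component $D$ of $Z$, the order of $h\,dx$ is less than the coefficient of $Z$. Choose $i$ such that $c=\ord_Dx_i$ is minimal. Then $x_ih$ belongs to $I$ but not to $I(Z+cD)$. There is therefore an ideal $I'$ with
\[
 I(Z+cD)\subseteq I'\subset I,\qquad\length(I/I')=1.
\]
Write $I=I'+(g)$, so that $(I':g)=\mm$. Multiplication by $g^p$ is then an isomorphism
\[
 A/\mm^{[p]}\xrightarrow{\ \sim\ }I^{[p]}/(I')^{[p]},
\]
and it commutes with the $\partial_i$. Let $u$ be the polynomial, of degree less than $p$ in each variable, which corresponds to the class of $f^a$.

Lemma \ref{lemma:Cartier} for $Z+cD$ gives $\mm^pf^a\subseteq(I')^{[p]}$, that is, $\mm^pu\subseteq\mm^{[p]}$. If a monomial $x^\beta$ occurs in $u$, then $x^{\beta^*}u\notin\mm^{[p]}$. So $|\beta^*|\leq p-1$, and
\[
 |\beta|\geq n(p-1)\geq2(p-1).
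\]
All derivatives of $u$ of order less than $p$ thus lie in $\mm^{p-1}$. The image of $\dd_a$ in $A/\mm^{[p]}$ is therefore contained in $\mm^{p-1}/\mm^{[p]}$, which gives the surjection.
\end{proof}

\subsection{} It remains to compare the two bounds.

\begin{proof}[Proof of Theorem \ref{thm:estimates}]
For large $p$ and $q=\lfloor tp\rfloor$, Lemmas \ref{lemma:upper} and \ref{lemma:lower} give
\[
 \frac1p\sum_{a<q}\ell(a/p)\leq\frac{\mu}{p^{n+2}}\binom{q+n}{n+2}.
\]
Letting $p\to\infty$ yields \eqref{eq:first}. If $n\geq2$ and $t=1$, we may add $p^{-n-2}\binom{p+n-1}{n+1}$ to the left hand side for each $a$ with $2p/d\leq a<p$. The sum of these terms tends to $(1-2/d)/(n+1)!$, and \eqref{eq:second} follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \S\ref{subsec:TS} and Theorem \ref{thm:curves}, it suffices to prove that \eqref{eq:strong} holds strictly when $n\geq2$ and $\mu\geq3$. If $d\geq3$, then \eqref{eq:second} gives
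\[
 (n+2)!\,\pg\leq\mu-\frac{n+2}3<\mu-1.
\]
If $d=2$, the splitting lemma allows us to write $f=g(x_0,\ldots,x_{n-1})+x_n^2$. By \S\ref{subsec:TS}, the germ $g$ has Milnor number $\mu$, and its counting function is $\ell_g(s)=\ell(s+1/2)$. Applying \eqref{eq:first} to $g$ with $t=1/2$, we find
\[
 (n+2)!\,\pg=(n+2)!\int_0^{1/2}\ell_g(s)\,ds\leq\frac{n+2}{2^{n+1}}\,\mu\leq\frac\mu2<\mu-1.\qedhere
\]
\end{proof}

\section{Relation to other conjectures}

It is conjectured in \cite{EF2} that the spectral measure $\frac1\mu\sum\delta_{\alpha_j}$ is dominated in convex order by the law of a sum of $n+1$ independent uniform variables on $[0,1]$. The estimate \eqref{eq:first} is this statement for the test functions $s\mapsto\max(t-s,0)$ with $t\leq1$. For $n=1$, both measures are symmetric about $1$, so they have the same mean and the inequality extends to all $t$. That conjecture therefore holds for plane curves. We do not prove it in higher dimensions.

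\end{document}
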